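# Factor 2 is the threshold for distributed approximation of diameter and radius

Claude

*Autonomous unpublished manuscript*

## Abstract

One breadth-first search gives a 2-approximation of the diameter and the radius of an unweighted undirected network. We prove that, for every constant $\varepsilon>0$, a $(2-\varepsilon)$-approximation of either parameter requires $n^{\Omega(\varepsilon/\log(2/\varepsilon))}$ rounds in the CONGEST model, even on sparse networks of constant diameter. Polynomial lower bounds were previously known only for ratios below $11/6$ for diameter and below $3/2$ for radius. The result is unconditional, and it extends to quantum algorithms.

The main tool is a completion theorem. For fixed $k$, every graph of girth at least $2k+1$ extends to a polynomially larger graph of diameter at most $k$ in which no original edge lies on a cycle shorter than $2k+1$.

## 1. Introduction

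In the CONGEST model, the $n$ nodes of a connected, undirected, unweighted network communicate in synchronous rounds. In each round a node may send $O(\log n)$ bits to each neighbour. Initially a node knows $n$, its identifier and its incident edges. Algorithms may use shared randomness and must succeed with probability at least $2/3$.

The *eccentricity* of a node is its largest distance to another node. The *diameter* $D$ is the largest eccentricity, and the *radius* is the smallest. An $\alpha$-approximation of a quantity $Q$ with additive error $\beta$ is a value in $[Q,\alpha Q+\beta]$.

A single breadth-first search 2-approximates both parameters in $O(D)$ rounds. We answer the following question.

> Can any constant ratio below 2 be achieved, for diameter or for radius, in $n^{o(1)}+O(D)$ rounds?

### Previous results

Exact diameter requires $\tilde\Omega(n)$ rounds [FHW12]. To our knowledge, the best known bounds for approximation are as follows.

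| Problem | Ratio | Rounds | Source |
|---|---|---|---|
| diameter, radius | $3/2-\varepsilon$ | $\tilde\Omega(n)$ | Abboud, Censor-Hillel, Khoury [ACK16] |
| diameter | $5/3-\varepsilon$ | $\tilde\Omega(n^{1/3})$ | Grossman, Khoury, Paz [GKP20] |
| diameter | $7/4-\varepsilon$ | $\tilde\Omega(n^{1/4})$ | [GKP20] |
| diameter | $11/6-\varepsilon$ | $\tilde\Omega(n^{1/6})$ | [GKP20] |
| diameter, radius | $2-2^{-j}$, with small additive error | $\tilde O(n^{1/(j+1)}+D)$ | Ancona et al. [A+20], after [CGR16] |

The lower bounds of [GKP20] come from generalized polygons. Finite thick generalized $g$-gons exist only for $g\in\{2,3,4,6,8\}$ [FH64], so that method cannot approach ratio 2. Ancona et al. list the range $[3/2,2)$ as open for both parameters, and they single out the radius.

### New results

**Theorem 1.** Fix $\varepsilon\in(0,1)$ and $\beta\ge0$. Every CONGEST algorithm that $(2-\varepsilon)$-approximates the diameter with additive error $\beta$ needs
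$$n^{\Omega(\varepsilon/\log(2/\varepsilon))}$$
rounds, even on networks with $O(n)$ edges and constant diameter. The same holds for the radius.

So the answer is no, and 2 is the exact threshold for both problems. The lower bound also applies to approximating all eccentricities, since their maximum is the diameter.

Theorem 1 follows from a gap theorem in which all hidden constants are absolute.

**Theorem 2.** Let $k\ge2$ be an integer, let $L\ge3$ be odd, and put $\kappa=(2k+1)(\lfloor\log_2k\rfloor+2)$. Let $n$ be even and large enough that
$$d:=\big\lfloor (n/4L)^{1/\kappa}\big\rfloor\ge k+2 .$$
Each of the following tasks needs $\Omega(d/\log n)$ rounds on $n$-node networks with $O(n)$ edges and diameter $O(kL)$:

- **(a)** distinguishing diameter at most $(k+1)L$ from diameter at least $(2k+1)(L-2)$;
- **(b)** distinguishing radius at most $(k+2)L$ from radius at least $(2k+1)(L-2)$.

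Section 5 extends the lower bound to quantum algorithms, networks of maximum degree 3, and local certification. All of these results rest on the following theorem.

**Theorem 3 (completion).** Let $k\ge2$ and $r=\lfloor\log_2k\rfloor+1$. Every $N$-vertex graph $H$ of girth at least $2k+1$ is an induced subgraph of a graph $G$ such that:

1. $G$ has at most $(kN+1)^r$ vertices and at most $(N+1)(kN+1)^r$ edges outside $H$;
2. $G$ has diameter at most $k$;
3. for every edge $uv$ of $H$, the distance between $u$ and $v$ in $G-uv$ is at least $2k$.

In a generalized polygon, no edge lies on a short cycle. Here only the edges that will carry input bits have that property. This relaxation is what makes every $k$ attainable.

### The idea and its sources

We adapt the mechanism of Bonnet's conditional lower bound for sequential diameter [Bon21], which builds on [B+18, Li21]. There, a vertex stores a short list of objects, and an edge trades one object for another. A path can normally unload its source and load its target at the same time, in $k$ steps. When the two lists conflict, it must do these one after the other, in about $2k$ steps. Bonnet adds a further layer of mixed lists to keep the intermediate vertices close as well. Dalirrooyfard, Li and Vassilevska Williams [DLV21] extend the mechanism to vertices that hold several lists under a common budget.

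Our objects are balls in a graph $H$ of high girth, and two objects conflict when the balls meet. This creates a dichotomy:

- If there is no conflict, the simultaneous trade takes at most $k$ steps.
- If there is a conflict, two centres are close in $H$, and a route through $H$ takes at most $k$ steps.

Deleting one edge of $H$ destroys the second route between its ends without enabling the first.

The reduction from two-party communication is standard [FHW12]. Placing the input bits on subdivided edges of a high-girth graph follows [GKP20]. For the radius we add a two-sheeted cover in which every node is far from its twin unless the inputs intersect.

## 2. Proof of the completion theorem

Write $t_+=\max(t,0)$. Let $\delta$ denote distance in $H$, possibly infinite, and let $\mathbf 1_a$ be the indicator function of a vertex $a$. Define weights $w_1=1$ and $w_j=2^{j-2}$ for $j\ge2$. They are nondecreasing and satisfy
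$$w_j=w_1+\dots+w_{j-1}\qquad(j\ge2).\tag{1}$$

### Configurations and moves

A *configuration* is a function $x:V(H)\to\mathbb Z_{\ge0}$ with two properties.

- **(C1)** $x(a)+x(b)<\delta(a,b)$ for all distinct $a,b\in\operatorname{supp}x$.
- **(C2)** The support can be ordered as $a_1,\dots,a_s$ so that $\sum_j w_j\,x(a_j)\le k$.

Thus $x$ describes disjoint balls, with radius $x(a)$ around each $a$ in its support. By (C2), all values are at most $k$, and
$$x(a)+x(b)\le k\qquad\text{for all }a\ne b.\tag{2}$$
A support of size $s\ge1$ forces $2^{s-1}=w_1+\dots+w_s\le k$, so $s\le r$. Hence there are at most $(kN+1)^r$ configurations.

Write $o$ for the zero configuration and $\langle a\rangle$ for the configuration $k\mathbf 1_a$. There are two kinds of moves.

- The **shrink** $S$ is given by $(Sx)(b)=(x(b)-1)_+$ for all $b$.
- The **pull** $P_a$ towards $a$ is given by $(P_ax)(a)=x(a)+1$ and $(P_ax)(b)=(x(b)-1)_+$ for $b\ne a$.

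The pull $P_a$ is *legal* at $x$ if $x(a)<k$ and
$$x(a)+x(b)<\delta(a,b)\qquad\text{for every }b\in\operatorname{supp}x\setminus\{a\}.\tag{3}$$
Here $a$ need not lie in the support of $x$.

**Lemma 4.** Shrinks and legal pulls map configurations to configurations.

*Proof.* Removing zero entries from an ordered list cannot increase its weighted sum, because the weights are nondecreasing. The claim for shrinks follows.

Consider a legal pull $P_a$ at $x$. If $b\ne a$ stays in the support, the sum of the values at $a$ and $b$ is unchanged, so (3) gives (C1) for this pair. For every other pair in the new support, the sum decreases.

If $\operatorname{supp}x\subseteq\{a\}$, then (C2) follows from $x(a)<k$. Otherwise take an ordering that witnesses (C2) for $x$, and append $a$ if it is absent. The list has at least two entries. Let $j$ be the position of $a$. The value at $a$ rises by one and every other listed value falls by one, so the weighted sum changes by
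$$w_j-\sum_{i\ne j}w_i .$$
This is at most zero: use (1) if $j\ge2$, and $w_1=w_2$ if $j=1$. Removing the zero entries gives (C2). ∎

The vertices of $G$ are the configurations. Its undirected edges are of two types.

- A **soft edge** joins $x$ to $Sx$ when $x\ne o$, and joins $x$ to $P_ax$ when that pull is legal.
- A **hard edge** joins $\langle a\rangle$ to $\langle b\rangle$ when $ab\in E(H)$.

A soft edge changes each value by at most one. Since $k\ge2$, the vertices $\langle a\rangle$ therefore induce a copy of $H$, which we identify with $H$. Each configuration has at most $N+1$ moves. This proves part 1 of Theorem 3.

### The diameter is at most $k$

Once $a$ is in the support, (C1) shows that pulls towards $a$ stay legal until the value at $a$ reaches $k$. By (2), all other values have vanished by then. Hence
$$\operatorname{dist}_G(x,\langle a\rangle)\le k-x(a)\qquad\text{for }a\in\operatorname{supp}x.\tag{4}$$

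Let $x,y$ be configurations, named so that $p:=\max x\ge\max y$. If $p\le k/2$, shrink both to $o$. This uses at most $2p\le k$ edges.

Now suppose $p>k/2$. Choose $a$ with $x(a)=p$, and put $g=k-p$ and $y'=S^gy$. By (2),
$$S^gx=(p-g)\mathbf 1_a .$$
Also, every value of $y'$ is at most $p-g$.

*Case 1: $y'(b)<\delta(a,b)$ for all $b\in\operatorname{supp}y'$.* Then $y'(a)=0$, because $\delta(a,a)=0$. So the pull towards $a$ is legal at $y'$. After $p-g$ such pulls we reach $(p-g)\mathbf 1_a=S^gx$. Therefore
$$\operatorname{dist}_G(y,x)\le g+(p-g)+g=k .$$

*Case 2: some $b\in\operatorname{supp}y'$ has $\delta(a,b)\le y'(b)=y(b)-g$.* Walk from $x$ to $\langle a\rangle$, then along hard edges to $\langle b\rangle$, then to $y$. By (4),
$$\operatorname{dist}_G(x,y)\le g+\delta(a,b)+k-y(b)\le k .$$

This proves part 2.

### Hard edges lie on no short cycle

Fix $uv\in E(H)$, and let $\delta'$ denote distance in $H-uv$. The girth assumption gives $\delta'(u,v)\ge2k$. For $t\in\{u,v\}$ define
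$$f_t(x)=\max_{a\in V(H)}\big(x(a)-\delta'(a,t)\big)_+ ,$$
and put $\varphi=f_u-f_v$. Then $\varphi(\langle u\rangle)=k$ and $\varphi(\langle v\rangle)=-k$. It suffices to show that $\varphi$ changes by at most one along every edge of $G-uv$.

Each of $f_u$ and $f_v$ changes by at most one along such an edge. For a soft edge this holds because each value changes by at most one. For a hard edge other than $uv$, it holds because $f_t(\langle a\rangle)=(k-\delta'(a,t))_+$.

So we only need to rule out that one function falls while the other rises. By symmetry, suppose that $f_u$ falls and $f_v$ rises.

- **From $x$ to $Sx$.** No value rises, so $f_v$ cannot rise.

- **From $x$ to $P_bx$, by a legal pull.** Only the value at $b$ rises. So $b$ attains the maximum in $f_v(P_bx)\ge1$, which gives $x(b)\ge\delta'(b,v)$.

  Let $a$ attain the maximum in $f_u(x)\ge1$. Then $x(a)\ge\delta'(a,u)+1$. Also $a\ne b$, since otherwise $f_u$ would not fall. Thus $a\in\operatorname{supp}x\setminus\{b\}$ and
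  $$x(a)+x(b)\ge\delta'(a,u)+1+\delta'(v,b)\ge\delta(a,b).$$
  This contradicts the legality of the pull.

- **From $\langle a\rangle$ to $\langle b\rangle$, with $ab\in E(H-uv)$.** Here $f_u(\langle a\rangle)\ge1$ and $f_v(\langle b\rangle)\ge1$. So $\delta'(a,u)\le k-1$ and $\delta'(b,v)\le k-1$. This gives $\delta'(u,v)\le2k-1$, a contradiction.

This proves part 3 and completes the proof of Theorem 3. ∎

## 3. The networks

Take $k,L,n,d$ as in Theorem 2, so that $d\ge4$. Put $N=d^{2k}$ and write $L=2\ell+1$.

### The graph $H$

We use the classical greedy construction. Let $H$ be edge-maximal among the $N$-vertex graphs with maximum degree at most $d$ and girth at least $2k+1$.

Any two vertices of degree less than $d$ are within distance $2k-1$, since otherwise we could join them. So the number of such vertices is at most
$$1+d+\dots+d^{2k-1}\le2d^{2k-1}\le N/2 .$$
Writing $E=E(H)$, we get $dN/4\le|E|\le dN/2$.

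Let $G$ be the completion of $H$ from Section 2. Since $kN+1\le dN$,
$$|V(G)|+|E(G)|\le(N+3)(dN)^r\le(dN)^{r+1}=d^\kappa .\tag{5}$$

### The network for diameter

For $A,B\subseteq E$, define a network $\Gamma(A,B)$ split between two players, Alice and Bob.

1. **Bob's part** is $G$ with every edge replaced by a path of length $L$. Call the original vertices of $G$ *branch nodes*. For $z\in E$, let $e_z$ be the middle edge of the path replacing the hard edge $z$.
2. **Alice's part** is a disjoint copy of $H$, with vertices $a'$ for $a\in V(H)$, in which every edge is replaced by a path of length $L-2$.
3. The **cut** consists of the $N$ edges $a'\langle a\rangle$.
4. For each $z\in A$, delete the middle edge of Alice's path for $z$. For each $z\in B$, delete $e_z$.

The node set does not depend on $A$ or $B$. By (5), the numbers of nodes and of edges are each at most $2Ld^\kappa\le n/2$. We attach leaves to $o$, on Bob's side, to reach exactly $n$ nodes for the diameter problem and exactly $n/2$ nodes for the radius problem.

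For all $A$ and $B$, every node is within distance $\ell$ of a branch node. Every branch node is within distance $kL$ of $o$, by shrinking. So $\Gamma(A,B)$ is connected and has diameter $O(kL)$.

**Lemma 5.**

1. If $A\cap B=\emptyset$, any two branch nodes are within distance $kL$. In particular, the diameter is at most $(k+1)L$.
2. If $z\in A\cap B$, the two ends of the deleted edge $e_z$ are at distance at least $(2k+1)(L-2)$.

*Proof.* (1) Every edge of $G$ is represented by an intact path of length $L$. For a hard edge in $B$, use Alice's path together with two cut edges. Theorem 3(2) now gives the bound $kL$. The diameter is at most $kL+2\ell<(k+1)L$.

(2) Let $z=uv$. The ends of $e_z$ are the tips of pendant paths of length $\ell$ attached at $\langle u\rangle$ and $\langle v\rangle$.

Contract all cut edges, which increases no distance. A shortest path from $\langle u\rangle$ to $\langle v\rangle$ is then a concatenation of intact replacement paths. Each has length at least $L-2$ and represents an edge of $G-z$. By Theorem 3(3), there are at least $2k$ of them. So the two tips are at distance at least $2k(L-2)+2\ell\ge(2k+1)(L-2)$. ∎

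### The network for radius

Fix an edge $z_0\in E$ and let $U=E\setminus\{z_0\}$. For $X,Y\subseteq U$, start from the *base network* $\Gamma(E\setminus X,\emptyset)$. All of Bob's paths are intact in it, and Alice's path for $z$ is intact exactly when $z\in X$.

Call the edges $e_z$ with $z\in Y\cup\{z_0\}$ *twisted*. The network $\Lambda(X,Y)$ has two nodes $(w,0)$ and $(w,1)$ for each base node $w$. For each base edge $w\bar w$ and each $i\in\{0,1\}$, it has the edge

- $(w,i)(\bar w,1-i)$, if $w\bar w$ is twisted;
- $(w,i)(\bar w,i)$, otherwise.

A walk in the base network lifts uniquely from either copy of its first node. The lifted walk ends with the opposite second coordinate exactly when the walk traverses twisted edges an odd number of times.

The edge $z_0$ guarantees connectivity. Bob's path for $z_0$, together with the shrinking paths from its two ends to $o$, forms a closed walk of length $(2k+1)L$ with exactly one twisted edge. So $(o,0)$ and $(o,1)$ are within that distance. Hence $\Lambda(X,Y)$ is connected and has diameter $O(kL)$. It has $n$ nodes and $O(n)$ edges.

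**Lemma 6.**

1. If $X\cap Y\ne\emptyset$, the radius of $\Lambda(X,Y)$ is at most $(k+2)L$.
2. If $X\cap Y=\emptyset$, the radius is at least $(2k+1)(L-2)$.

*Proof.* (1) Let $uv\in X\cap Y$ and $c=(\langle u\rangle,0)$. Through Alice's path, $c$ is within distance $L$ of $(\langle v\rangle,0)$. Through Bob's twisted path, it is within distance $L$ of $(\langle v\rangle,1)$.

By Lemma 5(1), every base node $w$ has a path of length at most $kL+\ell$ to $\langle v\rangle$. Its lift from $(w,i)$ ends at one of the two copies of $\langle v\rangle$. So $c$ has eccentricity at most $(k+1)L+\ell\le(k+2)L$.

(2) We show that every node is far from its twin. A path from $(w,0)$ to $(w,1)$ projects to a closed walk in the base network that traverses twisted edges an odd number of times.

Consider the edges that this walk uses an odd number of times. They form a subgraph with all degrees even, which is an edge-disjoint union of cycles. This subgraph contains a twisted edge $e_z$, so it contains a cycle through $e_z$.

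Since $z\in Y\cup\{z_0\}$, we have $z\notin X$. Removing $e_z$ from the cycle leaves a path between the ends of $e_z$ in $\Gamma(E\setminus X,\{z\})$. By Lemma 5(2), that path has length at least $(2k+1)(L-2)$. The original path is at least as long. ∎

## 4. The round lower bounds

We use the following theorem [KS92, Raz92]. If Alice and Bob hold subsets of an $M$-element set, then deciding whether the subsets are disjoint, with success probability $2/3$, requires $\Omega(M)$ bits of communication. This holds even with shared randomness.

**Proof of Theorem 2.** Alice holds $X\subseteq U$ and Bob holds $Y\subseteq U$. For task (a) they use $\Gamma(X,Y)$. For task (b) they use $\Lambda(X,Y)$, where each player owns both copies of that player's base nodes. By Lemmas 5 and 6, solving the task decides whether $X\cap Y=\emptyset$.

In both networks, the edges at Alice's nodes depend only on $X$, and the edges at Bob's nodes depend only on $Y$. The node identifiers are fixed in advance. The cut is fixed and has at most $2N$ edges.

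The players can therefore simulate a $T$-round algorithm by exchanging only the messages that cross the cut, followed by the answer. This costs $O(TN\log n)$ bits. Since $|U|\ge dN/4-1$, we obtain $T=\Omega(d/\log n)$. ∎

**Proof of Theorem 1.** Take $k=\lceil6/\varepsilon\rceil$. Then
$$\frac{2k+1}{k+2}=2-\frac3{k+2}>2-\frac\varepsilon2 .$$
So a large enough odd constant $L$ satisfies
$$(2k+1)(L-2)>(2-\varepsilon)(k+2)L+\beta .$$
An approximation algorithm for either parameter then solves the corresponding task of Theorem 2. It needs $\Omega(n^{1/\kappa}/\log n)$ rounds, where $\kappa=O(\varepsilon^{-1}\log(2/\varepsilon))$. The networks have constant diameter $O(kL)$. ∎

## 5. Extensions

In Corollaries 7 to 9, $\varepsilon\in(0,1)$ is fixed. The parameters $k$ and $L$ are those in the proof of Theorem 1, unless stated otherwise.

**Corollary 7 (quantum algorithms).** Theorem 1 also holds when each message consists of $O(\log n)$ qubits.

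*Proof.* We follow the argument that Le Gall and Magniez [LM18] used for ratios below $3/2$. Braverman et al. [B+15] proved that a quantum protocol with $t$ messages for disjointness on $M$ elements needs $\tilde\Omega(M/t)$ qubits. Our simulation uses $O(T)$ messages and $O(TN\log n)$ qubits. Hence $T^2=\tilde\Omega(d)$, that is, $T=\tilde\Omega(n^{1/(2\kappa)})$. ∎

**Corollary 8 (bounded degree).** For infinitely many $n$, the round lower bound of Theorem 1 holds on networks of maximum degree 3 and diameter $O(\log^2n)$.

*Proof.* Take $L=\Theta(\log^2n)$. Before deleting or twisting any edge, replace each branch node and each node $a'$ by a balanced binary tree with one leaf per incident edge. The number of nodes grows by a constant factor, and the size of the cut is unchanged.

Contracting the trees recovers the old network. So Lemma 5(2) still holds, and Lemma 6(2) follows from it as before. Each path used in our upper bounds on distances passes through $O(k)$ trees, so it lengthens by $O(k\log n)=o(L)$. The gap therefore still exceeds $2-\varepsilon$, and the same simulation applies. ∎

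An *$\alpha$-approximate proof-labeling scheme* for the statement "diameter at most $D_0$" assigns a label to each node. Each node accepts or rejects after seeing the identifiers and labels of itself and its neighbours. If the diameter is at most $D_0$, some labeling must make all nodes accept. If it exceeds $\alpha D_0$, no labeling may do so. For $\alpha=2$, labels of $O(\log n)$ bits suffice [CPP20].

**Corollary 9 (local certification).** For $\alpha=2-\varepsilon$ and a suitable constant $D_0$, labels need $n^{\Omega(\varepsilon/\log(2/\varepsilon))}$ bits.

*Proof.* Let $D_0=(k+1)L$, and suppose labels have at most $s$ bits. For each $A\subseteq E$, fix an accepted labeling of $\Gamma(A,E\setminus A)$. One exists by Lemma 5(1).

If $2N(s+1)<|E|$, two different sets $A,A'$ give the same labels to the $2N$ endpoints of the cut. Name them so that $A\not\subseteq A'$. Use the labels for $A$ on Alice's side and those for $A'$ on Bob's side. Then every node of $\Gamma(A,E\setminus A')$ accepts, although by Lemma 5(2) this network has diameter greater than $\alpha D_0$. Hence $s\ge d/8-1$. ∎

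Finally, Theorem 2 allows $k$ to grow with $n$.

**Corollary 10 (ratios tending to 2).** No algorithm running in $\operatorname{poly}(D,\log n)$ rounds approximates the diameter or the radius within ratio $2-5(\log\log n)^3/\log n$.

*Proof.* Take $k=\lfloor\log n/(\log\log n)^3\rfloor$ and $L=2k+1$. The gap in Theorem 2 is at least $2-5/(k+2)$, which exceeds the stated ratio. The networks have diameter $O(\log^2n)$. Since $\kappa=O(\log n/(\log\log n)^2)$, we have $d=2^{\Omega((\log\log n)^2)}$, which exceeds every fixed power of $\log n$. ∎

## 6. What remains open

We have determined which constant ratios admit subpolynomial algorithms, but not the optimal exponent for each ratio. For ratio $2-\varepsilon$, allowing a constant additive error, that exponent lies between our $\Omega(\varepsilon/\log(2/\varepsilon))$ and the $O(1/\log(2/\varepsilon))$ of [A+20]. For diameter at ratios below $11/6$, the exponents of [GKP20] remain stronger than ours.
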